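\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}

\title{Mansour's conjecture fails for product distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mansour's conjecture asserts that, under the uniform distribution, every size-$s$ DNF can be approximated to any constant error by a polynomial whose coefficients have total absolute value $\mathrm{poly}(s)$. The best bound known, $s^{O(\log\log s)}$, dates from 1992. We show that the assertion is false for general product distributions. With independent bits of bias $\Theta(1/\log s)$, there is a DNF that requires weight $s^{\Omega(\log\log s/\log\log\log s)}$ to do noticeably better than a constant function. With uniform variables over an alphabet of size $\Theta(\log s)$, we determine the answer to be $s^{\Theta(\log\log s)}$, so Mansour's bound is optimal there.

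The lower bounds come from hiding a random permutation among independent variables, so that a DNF can test its cycle structure. The case of uniform bits remains open.
\end{abstract}

\section{Introduction}

A DNF is a union of simple sets, and one would like to replace that union by a short linear combination of simple functions. Inclusion--exclusion does this exactly, at exponential cost. Mansour~\cite{Man95} showed that on uniformly random bits, a small error buys an enormous saving. For constant error, his result and his conjecture~\cite{Man94} read as follows.

\medskip
\noindent{\bf Mansour's theorem.} {\it Under the uniform distribution, every size-$s$ DNF is within mean squared error $\eps$ of a polynomial with Fourier $1$-norm $s^{O_\eps(\log\log s)}$.}

\medskip
\noindent{\bf Mansour's conjecture.} {\it The bound can be improved to $s^{O_\eps(1)}$.}
\medskip

Both are usually phrased by counting Fourier coefficients. That is equivalent, by Cauchy--Schwarz in one direction and by discarding small coefficients in the other. The original conjecture also predicts the exponent $O(\log(1/\eps))$.

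The $1$-norm formulation is the one used in agnostic learning~\cite{GKK08}, and it makes sense under any distribution: a term has Fourier $1$-norm $1$ no matter how its inputs are drawn. It is natural to ask whether independence of the variables is all that the conjecture needs. We show that it is not, and that the $\log\log s$ in Mansour's theorem is necessary once the variables may be biased or many-valued (for biased bits, up to a $\log\log\log s$ factor). We do not settle the conjecture for uniform bits.

Our lower bounds allow far more than parities. A \emph{product function} is a function $x\mapsto\prod_i\phi_i(x_i)$ with $|\phi_i|\le1$; parities and conjunctions are examples. The \emph{weight} $\wt(P)$ is the infimum of $\sum_j|c_j|$ over all ways to write $P=\sum_jc_j\Phi_j$ with product functions $\Phi_j$. It is never larger than the Fourier $1$-norm. For a $\{0,1\}$-valued $f$ and a given distribution, put
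\[
\wt_\eps(f)=\inf\{\wt(P):\E|f-P|^2\le\eps\}.
\]
The constant $1/2$ has error $1/4$, so only $\eps<1/4$ is of interest. Let $\mu_p$ be the distribution in which each bit is $1$ independently with probability $p$.

\begin{theorem}[Biased bits]\label{thm:bits}
There is an absolute constant $c>0$ such that for every $\eps<1/4$ there is a $C$ with the following property. For all $0<p\le1/C$ and $s\ge2^{C/p}$, some size-$s$ DNF $f$ satisfies, under $\mu_p$,
\[
\wt_\eps(f)\ge s^{\,c\log(1/p)/\log\log(1/p)}.
\]
In particular, $p=C/\log s$ gives $\wt_\eps(f)\ge s^{\Omega(\log\log s/\log\log\log s)}$.
\end{theorem}

Over a larger alphabet, a \emph{term} is a conjunction of conditions $x_i\in A_i$, that is, a combinatorial rectangle. A size-$s$ DNF is again an OR of at most $s$ terms.

\begin{theorem}[Large alphabets]\label{thm:alphabet}
There is an absolute constant $c>0$ such that for every $\eps<1/4$ there is a $C$ with the following property. For all $q\ge C$ and $s\ge2^{Cq}$, some size-$s$ DNF $f$ over the alphabet $[q]$ satisfies, under the uniform distribution,
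\[
\wt_\eps(f)\ge s^{\,c\log q}.
\]
\end{theorem}

In the other direction, Mansour's theorem survives in both settings.

\begin{theorem}[Upper bound]\label{thm:upper}
Consider a product distribution in which every value of every variable has probability at least $p$, where $p\le1/2$. For every size-$s$ DNF $f$ and $0<\eps\le1/2$,
\[
\wt_\eps(f)\le\big(\log(s/\eps)/p\big)^{O(\log(s/\eps)\log(1/\eps))}.
\]
\end{theorem}

Thus for fixed $0<\eps<1/4$ and $q=\lfloor(\log s)/C\rfloor$, the largest possible value of $\wt_\eps(f)$ is $s^{\Theta(\log\log s)}$. For bits of bias $C/\log s$, the exponent is determined up to a factor $\log\log\log s$.

Applications to learning and pseudorandomness use absolute error rather than squared error. The conjectured exponent $O(\log(1/\eps))$ fails for this weaker notion too.

\begin{theorem}[Absolute error]\label{thm:lone}
There is an absolute constant $c>0$ such that the following holds for all large $s$, with $\eps=c/\sqrt{\log\log s}$ and $W=s^{\,c\log\log s/\log\log\log s}$. For some $p\ge1/\log^2s$ there is a size-$s$ DNF $f$ such that, under $\mu_p$:
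\begin{enumerate}
\item[(i)] every $P$ with $\E|f-P|\le\eps$ has $\wt(P)\ge\eps W$;
\item[(ii)] passing from $\mu_p$ to a certain distribution $\mu'\le2\mu_p$ changes the mean of every product function by at most $1/W$, but changes the mean of $f$ by at least $2\eps$.
\end{enumerate}
\end{theorem}

\subsection{Other related work}

Under the uniform distribution, Klivans, Lee, and Wan~\cite{KLW10} proved the conjecture for random DNFs and for DNFs of constant read. Lecomte and Tan~\cite{LT21}, whose paper is our starting point, obtained $s^{O_\eps(\log\log k)}$ for read-$k$ DNFs by relating Fourier coefficients to covers by terms, and asked whether that bound can be improved. Wu and Peng, and Gajulapalli and Saraogi, have since proved the conjecture for read up to $s^{O(1/\log\log s)}$; see the account in~\cite[Section~1.4]{Ghe26}. Kelman et al.~\cite{KKLMS20} extended Mansour's bound to all functions of total influence $O(\log s)$. Gheorghiu~\cite{Ghe26} recently gave a polynomial-time agnostic learner for DNFs at constant error that bypasses the conjecture.

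Earlier lower bounds for DNFs~\cite{Man95,DETT10,Ghe26} reach $s^{\Omega(\log(1/\eps))}$, and so are consistent with the conjecture. To our knowledge, no superpolynomial lower bound on weight at constant error was known under any product distribution. Aaronson~\cite{Aar11} showed that a distribution can look random to short conjunctions and still be detected by a circuit of depth three. Theorem~\ref{thm:lone}(ii) is a statement of a similar kind at depth two, with a different notion of looking random.

\subsection{Our techniques}

\paragraph{Long cycles are hard to approximate.}
Let $\pi$ be a uniform permutation of $[k]$. The event that $\pi$ has no cycle longer than $2k/3$ is a union of at most $2^k$ events of the form $\pi(I)=I$. Yet a constant fraction of its variance lies on characters whose Young diagrams have $\Omega(k)$ rows. The correlation of such a character with a product function is an average of large determinants, and Hadamard's inequality makes it $k^{-\Omega(k)}$. The gap between $2^k$ and $k^{\Omega(k)}$ is the source of the $\log\log s$. The character computation is a case of a formula of Alon and Kozma~\cite{AK13}. Hadamard's inequality is the standard way to bound the spectral norm of the determinant tensor, as in~\cite{Der16}. The obstruction resembles the parity problem of sieve theory, with invariant sets in place of divisors.

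\paragraph{Finding a permutation among independent variables.}
A random map restricts to a random bijection on the points that collide with no other point. Naming that bijection takes $k\log k$ bits, which we cannot afford. Instead, our terms name only its domain and range, as part of a solution to an integer minimization problem. Every \emph{optimal} solution names them correctly. A DNF cannot check optimality, but it can demand a cost so low that a constant fraction of the inputs achieving it can do no better.

\paragraph{Amplification.}
This yields a rarely satisfied DNF with a constant fraction of its squared norm invisible to product functions. An AND of independent copies raises the fraction to nearly $1$, and an OR of independent copies then balances the function.

\section{Preliminaries}

\subsection{Weight and discrepancy}

For a real function $H$ on a finite product space, let $\disc(H)=\sup_\Phi|\E[H\Phi]|$, over all (complex-valued) product functions $\Phi$. We write $H_1\otimes H_2$ for the product of two functions on disjoint sets of variables. The following is immediate from the definitions and independence.

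\begin{fact}\label{fact:disc}
Discrepancy satisfies the triangle inequality, and
\[
\disc(H)\le\E|H|,\qquad \disc(H_1\otimes H_2)=\disc(H_1)\disc(H_2),\qquad |\E[HP]|\le\disc(H)\wt(P).
\]
\end{fact}

\subsection{DNFs on uniform bits}

We need the two ingredients of Mansour's proof only for Theorem~\ref{thm:upper}. See~\cite{Man95} and~\cite[Sections~2 and~3]{LT21}.

\begin{fact}\label{fact:mansour}
Let $F:\{-1,1\}^n\to\{0,1\}$ be a DNF of size $s$ and width $W$.
\begin{enumerate}
\item[(i)] For $\delta\le1/2$, we have $\sum_{|S|\ge d_0}\widehat F(S)^2\le\delta$, where $d_0=O(\log(s/\delta)\log(1/\delta))$ depends only on $s$ and $\delta$.
\item[(ii)] For every $d$, we have $\sum_{|S|=d}|\widehat F(S)|\le\binom{Wd}{d}4^d\le(4eW)^d$.
\end{enumerate}
\end{fact}

\subsection{Characters of the symmetric group}

For a partition $\lambda$ of $k$, let $\rho_\lambda$ be the corresponding irreducible unitary representation of $S_k$, with character $\chi_\lambda$ and dimension $d_\lambda$. We use the following standard facts~\cite{Sag01}. The characters are real and orthonormal under the uniform distribution, $\chi_{(k)}=1$, and $|\chi_\lambda|\le d_\lambda$. The dimension $d_\lambda$ is the number of standard Young tableaux of shape $\lambda$. By the branching rule, if $\lambda$ has at least $j$ rows, then the restriction of $\rho_\lambda$ to $S_j$ contains the sign representation.

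A \emph{rim hook} is an edge-connected skew diagram with no $2\times2$ square. Its \emph{height} is its number of rows minus one.

\begin{fact}[Murnaghan--Nakayama rule]\label{fact:mn}
If $\pi$ consists of an $\ell$-cycle and a permutation $\tau$ of the other $k-\ell$ points, then $\chi_\lambda(\pi)=\sum_\nu(-1)^{\mathrm{height}(\lambda/\nu)}\chi_\nu(\tau)$, summed over all $\nu$ such that $\lambda/\nu$ is a rim hook with $\ell$ cells.
\end{fact}

\subsection{Miscellaneous}

Logarithms are binary unless written $\ln$. From here on, all implied constants are absolute.

\section{Long cycles and determinants}\label{sec:perm}

Let $g_k:S_k\to\{0,1\}$ indicate that every cycle has length at most $2k/3$.

\begin{lemma}\label{lem:invariant}
We have $g_k(\pi)=1$ if and only if $\pi(I)=I$ for some $I\subseteq[k]$ with $k/3\le|I|\le2k/3$.
\end{lemma}
\begin{proof}
If $I$ exists, each cycle lies in $I$ or in its complement. Conversely, suppose $g_k(\pi)=1$. If some cycle has length at least $k/3$, take it as $I$. Otherwise add cycles one at a time until their union first has size at least $k/3$.
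\end{proof}

Let $\Lambda$ be the set of partitions of $k$ of the form
\[
\lambda=(a,b,1^j),\qquad 1\le b\le k/3,\qquad k/6\le j\le k/3,\qquad a=k-b-j.
\]
Here $a\ge k/3\ge b$, and $|\Lambda|=(1+o(1))k^2/18$. We show that these characters see $g_k$ but do not see product functions.

\begin{lemma}\label{lem:coeff}
For $\lambda=(a,b,1^j)\in\Lambda$, we have $\E[g_k\chi_\lambda]=(-1)^j/(k-b+1)$.
\end{lemma}
\begin{proof}
For $\ell>2k/3$, let $c_\ell$ indicate that $\pi$ has an $\ell$-cycle, so that $g_k=1-\sum_{\ell>2k/3}c_\ell$. Put $r=k-\ell<k/3$. We have $\E c_\ell=1/\ell$, and given the cycle, $\pi$ is uniform on the other $r$ points. Averaging Fact~\ref{fact:mn} over those points leaves only $\nu=(r)$, which is the empty partition if $r=0$.

The diagram $\lambda/(r)$ occupies columns $r+1,\dots,a$ of the first row, a nonempty range because $r<a$, and columns $1,\dots,b$ of the second row. It is disconnected if $b\le r$, and contains a $2\times2$ square if $b\ge r+2$. If $b=r+1$, it is a rim hook of height $j+1$. So $\E[c_\ell\chi_\lambda]$ vanishes except at $\ell=k-b+1>2k/3$, where it equals $(-1)^{j+1}/\ell$. Since $\E\chi_\lambda=0$, the lemma follows.
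\end{proof}

A \emph{product function on $S_k$} is a function $\Phi(\pi)=\prod_{i=1}^kZ_{i,\pi(i)}$ with all $|Z_{i,i'}|\le1$.

\begin{lemma}\label{lem:det}
If $\lambda$ has at least $j$ rows and $\Phi$ is a product function on $S_k$, then
\[
|\E[\chi_\lambda\Phi]|\le d_\lambda^2\,j^{j/2}/j!\,.
\]
\end{lemma}
\begin{proof}
For $J\subseteq[k]$ of size $j$, let $Q_J=\frac1{j!}\sum_{\tau\in S_J}\sgn(\tau)\rho_\lambda(\tau)$. This is an orthogonal projection, and it is nonzero by the branching rule. Its average over $J$ commutes with $\rho_\lambda$. By Schur's lemma the average is $\xi$ times the identity, and taking traces gives $\xi\ge1/d_\lambda$. Therefore
\[
\xi\,\E_\pi[\chi_\lambda(\pi)\Phi(\pi)]
=\E_{J,\pi}\big[\operatorname{tr}(\rho_\lambda(\pi)Q_J)\,\Phi(\pi)\big]
=\E_{J,\pi}\Big[\chi_\lambda(\pi)\cdot\frac1{j!}\sum_{\tau\in S_J}\sgn(\tau)\Phi(\pi\tau^{-1})\Big].
\]
The inner sum equals $\det(Z_{i,\pi(i')})_{i,i'\in J}\cdot\prod_{i\notin J}Z_{i,\pi(i)}$. By Hadamard's inequality its modulus is at most $j^{j/2}$. Finally, $|\chi_\lambda|\le d_\lambda$.
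\end{proof}

\begin{lemma}\label{lem:hk}
For all large $k$ there is $h_k:S_k\to\mathbb R$ with $\E h_k=0$ and $\E[g_kh_k]=\E h_k^2\ge1/20$, such that $|\E[h_k\Phi]|\le k^{-k/13}$ for every product function $\Phi$ on $S_k$.
\end{lemma}
\begin{proof}
Let $h_k=\sum_{\lambda\in\Lambda}\E[g_k\chi_\lambda]\chi_\lambda$. It has mean zero, and Lemma~\ref{lem:coeff} gives $\E[g_kh_k]=\E h_k^2\ge|\Lambda|/k^2\ge1/20$.

A standard tableau of shape $(a,b,1^j)$ is determined by the sets of entries in its first two rows, so $d_\lambda\le3^k$. Using Lemma~\ref{lem:det}, $j!\ge(j/e)^j$, and $j\ge k/6$, we get for large $k$
\[
|\E[h_k\Phi]|\le k^2\cdot9^k\cdot\big(e\sqrt{6/k}\big)^{k/6}=2^{O(k)}k^{-k/12}\le k^{-k/13}.\qedhere
\]
\end{proof}

\section{How can a DNF find a permutation in its input?}\label{sec:embed}

We treat alphabets and biased bits together. An input $x$ is a list of $N$ independent, identically distributed \emph{rows} $X_1,\dots,X_N$, each a subset of a set $[q]$ of \emph{columns}. Throughout, $q$ is large and $m=\lfloor q/64\rfloor$.
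\begin{itemize}
\item In the \emph{alphabet model}, each row is a uniform singleton. We set $L=1$, $N=m$, and $w=m$.
\item In the \emph{biased model}, we start from a small $p$ and set $L=\lceil\log(1/p)\rceil$, $q=\lfloor1/(pL)\rfloor$, $N=mL$, and $w=m\log L$. Each row is the support of $q$ bits drawn from $\mu_p$. Note that $\log m=\Theta(L)$.
\end{itemize}
In either model, any conjunction of conditions $X_i\subseteq Y$ and $X_i\supseteq Y$ is a term, or is unsatisfiable. Writing $\sigma=\Pr[|X_i|=1]$, we have
\begin{equation}\label{eq:rows}
m/2\le N\sigma\le m,\qquad N\Pr[|X_i|\ge2]\le m/L.
\end{equation}
For the biased model this follows from $\sigma=qp(1-p)^{q-1}$ and $\Pr[|X_i|\ge2]\le(qp)^2$. Let $\mu$ be the distribution of $x$.

Say that $\pi\in S_k$ \emph{preserves} a set partition of $[k]$ if it maps every part onto itself. This section proves the following.

\begin{proposition}\label{prop:embed}
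In either model there are events $\cG\subseteq\cE$, and for each $x\in\cG$ an integer $k(x)\in[m/128,q]$ and a permutation $\pi_x\in S_{k(x)}$, with these properties.
\begin{enumerate}
\item[(i)] $\mu(\cG)\ge\kappa\max\{\mu(\cE),2^{-4m}\}$, where $\kappa=2^{-16}$.
\item[(ii)] $\cG$ is a disjoint union of classes. On each class, $\mu(x)$ and $k=k(x)$ are constant, $x\mapsto\pi_x$ is a bijection onto $S_k$, and every product function of $x$ is a product function of $\pi_x$.
\item[(iii)] For each $k\le q$, let $\cJ_k$ be any family of at most $R$ set partitions of $[k]$. Then there is a DNF $g$ of size $R\cdot2^{O(w)}$ that vanishes outside $\cE$, and that accepts $x\in\cG$ exactly when $\pi_x$ preserves a member of $\cJ_{k(x)}$.
\end{enumerate}
\end{proposition}

\subsection{Witnesses and their costs}

The \emph{load} of a column $v$ is $d_v=\#\{i:X_i=\{v\}\}$. Define
\[
V(x)=\{v:d_v=1\},\qquad U(x)=\{i:X_i=\{v\}\text{ for some }v\in V(x)\}.
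\]
These sets have the same size, which we call $k(x)$. List them in increasing order as $v_1,\dots,v_k$ and $u_1,\dots,u_k$, and define $\pi_x$ by $X_{u_i}=\{v_{\pi_x(i)}\}$.

\begin{definition}
A \emph{witness} consists of disjoint sets of rows $A,U,D$, disjoint sets of columns $B,V$, and a two-element set $Y_i\subseteq[q]$ for each $i\in D$. An input \emph{satisfies} it if
\[
X_i\subseteq B\ \ (i\in A),\qquad X_i\subseteq V\ \ (i\in U),\qquad X_i\supseteq Y_i\ \ (i\in D),
\]
and all other rows are empty. Its \emph{cost} is $|A|+3|U|+4|B|+|V|$.
\end{definition}

Put $\Psi(x)=\sum_v\psi(d_v)$, where $\psi(0)=0$, $\psi(1)=4$, and $\psi(d)=4+d$ for $d\ge2$.

\begin{lemma}\label{lem:cost}
Every witness satisfied by $x$ has cost at least $\Psi(x)$, and equality forces $U=U(x)$ and $V=V(x)$. Equality is attained by a witness in which $A\cup U$ is the set of singleton rows and $D$ is the set of rows of size at least two.
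\end{lemma}
\begin{proof}
In a satisfied witness, every singleton row belongs to $A\cup U$. Charge to a column $v$ its own cost and the costs of the $d=d_v$ rows equal to $\{v\}$. If $v\in B$, those rows are in $A$ and the charge is $4+d$. If $v\in V$, they are in $U$ and the charge is $1+3d$. Otherwise $d=0$ and the charge is $0$.

The smallest possible charge is $\psi(d)$, and exactly one option achieves it: $v\notin B\cup V$ for $d=0$, $v\in V$ for $d=1$, and $v\in B$ for $d\ge2$. The only uncharged costs come from non-singleton rows in $A\cup U$, and they are positive. So the cost is at least $\Psi(x)$. If equality holds, then $V=V(x)$ and $U$ contains only singleton rows, which forces $U=U(x)$.

To attain equality, take the best option for each column, place the singleton rows accordingly, and put each larger row in $D$ with any two of its elements.
\end{proof}

\subsection{Choosing the threshold}

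Let $K=2^{19}$. Call $x$ \emph{good} if $k(x)\ge m/128$, at most $Km$ rows are singletons, and at most $Km/L$ rows have size at least two. We want a cost $t$ such that a constant fraction of the inputs with $\Psi\le t$ are good and have $\Psi=t$. We find it by exponential tilting.

\begin{lemma}\label{lem:threshold}
There is an integer $t\ge0$ with
\[
\mu(x\text{ is good and }\Psi(x)=t)\ge\kappa\max\{\mu(\Psi\le t),2^{-4m}\}.
\]
\end{lemma}
\begin{proof}
Let $Z=\E_\mu2^{-\Psi}$ and $\nu(x)=\mu(x)2^{-\Psi(x)}/Z$. Since $\psi(d)\le4d$, Jensen's inequality and~\eqref{eq:rows} give $Z\ge2^{-4m}$.

All increments of $\psi$ lie in $[0,4]$. Hence, given the other rows, the $\nu$-probability of any value of $X_i$ is within a factor $16$ of its $\mu$-probability. By~\eqref{eq:rows}, under $\nu$ the expected number of singleton rows is at most $16m$, and that of larger rows is at most $16m/L$.

Row $i$ is in $U(x)$ exactly when it is $\{v\}$ for a column $v$ that gets no load from the other rows. The expected number of such columns is at least $q-16m\ge3q/4$. So
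\[
\E_\nu k(x)\ge N\cdot\frac{\sigma}{16q}\cdot\frac{3q}4\ge\frac{3m}{128}.
\]
As $k(x)\le q\le128m$, it follows that $\nu(k(x)\ge m/128)\ge2^{-13}$. By Markov's inequality, each of the other two conditions for goodness fails with $\nu$-probability at most $2^{-15}$. Thus $\nu(\text{good})\ge2^{-14}=4\kappa$.

Write $a_t=\mu(\text{good},\Psi=t)$ and $b_t=\mu(\Psi\le t)$. Then
\[
\sum_{t\ge0}2^{-t}a_t=Z\,\nu(\text{good})\ge4\kappa Z,
\qquad
\sum_{t\ge0}2^{-t}(b_t+Z)=2Z+2Z=4Z.
\]
So some $t$ has $a_t\ge\kappa(b_t+Z)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:embed}]
With $t$ from Lemma~\ref{lem:threshold}, let $\cE=\{\Psi\le t\}$ and let $\cG$ be the set of good inputs with $\Psi=t$. This gives (i).

For (ii), the class of $x$ consists of the $k(x)!$ inputs obtained by permuting the contents of the rows in $U(x)$. Doing so preserves $\mu$, all loads, the sets $U(x)$ and $V(x)$, and goodness, and it produces each permutation once. Within the class, a product function is a constant of modulus at most one times $\prod_i\phi_{u_i}(\{v_{\pi_x(i)}\})$, where $\phi_u$ collects the factors in row $u$. The constant can be absorbed into the first factor.

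For (iii), call a witness \emph{admissible} if it is satisfiable, has cost $t$, and obeys
\[
|U|=|V|,\qquad |A\cup U|\le Km,\qquad |D|\le Km/L.
\]
For $I\subseteq[|U|]$, let $U_I$ and $V_I$ consist of the elements of $U$ and $V$ whose ranks lie in $I$. The DNF $g$ has one term for each admissible witness and each partition in $\cJ_{|U|}$. The term requires that $x$ satisfy the witness, and that $X_i\subseteq V_I$ for every part $I$ and every $i\in U_I$.

By Lemma~\ref{lem:cost}, $g$ vanishes outside $\cE$. If $x\in\cG$, the same lemma shows that $x$ satisfies some admissible witness, and that every such witness has $U=U(x)$ and $V=V(x)$. The extra conditions then say precisely that $\pi_x$ preserves the partition.

It remains to count admissible witnesses. In the alphabet model $D$ is empty, so there are at most $3^N3^q=2^{O(m)}$. In the biased model, the number of choices for the set $A\cup U\cup D$ is at most
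\[
\sum_{j\le2Km}\binom Nj\le L^{2Km}(1+1/L)^N\le L^{2Km}e^m.
\]
There are at most $3^{2Km}$ ways to split it, and $3^q$ choices of $B,V$. Since $q\le2^L$, the pairs $Y_i$ can be chosen in at most $q^{2Km/L}\le2^{2Km}$ ways. The total is $2^{O(w)}$.
\end{proof}

\section{Proof of our main theorems}

\subsection{Lower bounds at constant error}

We first combine the last two sections.

\begin{lemma}\label{lem:base}
In either model there are a DNF $g$ of size $2^{O(w)}$ and mean $\alpha\ge2^{-O(m)}$, and a real function $h$, such that
\[
\E h=0,\qquad \E[gh]=\E h^2\ge\theta_0\alpha,\qquad \disc(h)\le2^{-\Omega(m\log m)},
\]
where $\theta_0=\kappa/20$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:embed} with $\cJ_k$ the partitions $\{I,[k]\setminus I\}$ with $k/3\le|I|\le2k/3$, and $R=2^q$. By Lemma~\ref{lem:invariant}, $g(x)=g_{k(x)}(\pi_x)$ on $\cG$. Set $h(x)=h_{k(x)}(\pi_x)$ on $\cG$, and $h=0$ elsewhere.

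Applying Lemma~\ref{lem:hk} on each class gives $\E h=0$, the discrepancy bound, and $\E[gh]=\E h^2\ge\mu(\cG)/20$. Since $\alpha\le\mu(\cE)$, this is at least $\theta_0\max\{\alpha,2^{-4m}\}$. Finally, $g-h$ is orthogonal to $h$, so $\alpha=\E g^2\ge\E h^2\ge\theta_02^{-4m}$.
\end{proof}

\begin{lemma}\label{lem:amplify}
For every $\eps<1/4$ there is an $r_0$ such that, in either model, for all large $m$ and all integers $r\ge r_0$, some DNF $f$ of size $2^{O(rw)}$ on independent copies of the input has $\wt_\eps(f)\ge2^{\Omega(rm\log m)}$.
\end{lemma}
\begin{proof}
Take $g,h,\alpha$ from Lemma~\ref{lem:base}. Write $\E h^2=\theta\alpha$ with $\theta\ge\theta_0$, and put $y=g-h$. Then $\E[yh]=0$, $\E y=\alpha$, and $\E y^2=(1-\theta)\alpha$. In particular $\E|y|\le1$, and $\alpha^2\le\E y^2$ gives $\alpha\le1-\theta$. Let $\eta=e^{-\theta_0r/8}$, which is as small as we like if $r_0$ is large.

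\emph{The AND.} Let $G=g^{\otimes r}$. This is a DNF of size $2^{O(rw)}$ and mean $a=\alpha^r\le\eta$. Expand $G=\sum_{T\subseteq[r]}u_T$, where $u_T$ has the factor $h$ in the copies indexed by $T$ and the factor $y$ in the others. The $u_T$ are orthogonal, with $\E u_T^2=a\,\theta^{|T|}(1-\theta)^{r-|T|}$, and only $u_\emptyset$ has nonzero mean. Put
\[
\widetilde G=\sum_{|T|<\theta r/2}u_T.
\]
The Chernoff bound and Fact~\ref{fact:disc} give
\begin{equation}\label{eq:and}
\E\widetilde G=a,\qquad \E\widetilde G^2\le\eta a,\qquad \disc(G-\widetilde G)\le2^r\disc(h)^{\theta_0r/2}.
\end{equation}

\emph{The OR.} Let $M=\lfloor(\ln2)/a\rfloor\le2^{O(rm)}$. On $M$ independent copies, define
\[
f=1-\prod_{b=1}^M(1-G_b),\qquad \widetilde f=1-\prod_{b=1}^M(1-\widetilde G_b),\qquad H=f-\widetilde f.
\]
Then $f$ is a DNF of size $2^{O(rw)}$, and $\E f=\E\widetilde f=1-(1-a)^M=1/2+O(\eta)$.

By~\eqref{eq:and}, the number $z=\E(1-\widetilde G)^2$ satisfies $(1-a)^2\le z\le1-2a+\eta a\le1$. Hence
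\[
\Var\widetilde f=z^M-(1-a)^{2M}\le M\big(z-(1-a)^2\big)\le M\eta a\le\eta.
\]
So $H$ is within $L^2$ distance $\sqrt\eta$ of $f-\E f$, and therefore
\begin{equation}\label{eq:H}
\E[fH]=\tfrac14+O(\sqrt\eta),\qquad \|H\|_2=\tfrac12+O(\sqrt\eta).
\end{equation}
On the other hand, $H$ telescopes:
\[
H=\sum_{b=1}^M\Big(\prod_{b'<b}(1-G_{b'})\Big)(G_b-\widetilde G_b)\Big(\prod_{b'>b}(1-\widetilde G_{b'})\Big).
\]
Both $\E|1-G|$ and $\E|1-\widetilde G|\le\sqrt z$ are at most one. By Fact~\ref{fact:disc} and~\eqref{eq:and},
\[
\disc(H)\le\Delta,\qquad\text{where }\Delta=2^{O(rm)}\cdot2^{-\Omega(rm\log m)}=2^{-\Omega(rm\log m)}
\]
once $m$ exceeds an absolute constant.

Now let $\wt(P)\le\Delta^{-1/2}$. Then $|\E[HP]|\le\Delta^{1/2}\le\eta$, so by~\eqref{eq:H} and Cauchy--Schwarz,
\[
\|f-P\|_2\ge\frac{\E[fH]-|\E[HP]|}{\|H\|_2}\ge\tfrac12-O(\sqrt\eta).
\]
This exceeds $\sqrt\eps$ when $r_0$ is large enough.
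\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:bits} and~\ref{thm:alphabet}]
Let $2^{C_1rw}$ be the size bound in Lemma~\ref{lem:amplify}, and take $r=\lfloor(\log s)/(C_1w)\rfloor$. We have $w\le q$ in the alphabet model and $w\le qL\le1/p$ in the biased model. So for large $C$, the hypotheses ensure that $m$ is large and $r\ge\max\{r_0,1\}$. The lemma gives
\[
\wt_\eps(f)\ge s^{\Omega(m\log m/w)}.
\]
The exponent is $\Omega(\log q)$ in the alphabet model, and $\Omega(L/\log L)$ in the biased model.
\end{proof}

\subsection{A lower bound for absolute error}

For absolute error we need a bounded test function. We use the sign of the permutation, at the price of a slowly decaying correlation.

\begin{proof}[Proof of Theorem~\ref{thm:lone}]
Let $\gamma(\pi)$ be the number of cycles of $\pi$. For uniform $\pi\in S_k$, it is a sum of independent Bernoulli variables with means $1,1/2,\dots,1/k$. By Chebyshev's inequality, some $j=O(\log k)$ has $\Pr[\gamma=j]=\Omega(1/\sqrt{\log k})$. Since $\sgn(\pi)=(-1)^{k-\gamma(\pi)}$,
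\[
\big|\E[\sgn\cdot\one_{\gamma\ge j}]-\E[\sgn\cdot\one_{\gamma\ge j+1}]\big|=\Pr[\gamma=j].
\]
So there are $j_k\in\{j,j+1\}$ and $\zeta_k\in\{-1,1\}$ with $\zeta_k\E[\sgn\cdot\one_{\gamma\ge j_k}]=\Omega(1/\sqrt{\log k})$.

A permutation has at least $j_k$ cycles exactly when it preserves a partition into $j_k$ nonempty parts. Apply Proposition~\ref{prop:embed} in the biased model to these partitions. There are at most $j_k^k$ of them, so $g$ has size $2^{O(m\log\log m)}$. Let $h(x)=\zeta_{k(x)}\sgn(\pi_x)$ on $\cG$, and $h=0$ elsewhere. Put $\beta=\mu(\cE)$. Working class by class, and using Lemma~\ref{lem:det} with $\lambda=(1^k)$ and all $k$ rows, we get
\[
\E h=0,\qquad \E[gh]=\Omega(\beta/\sqrt{\log m}),\qquad \disc(h)\le\beta\,2^{-\Omega(m\log m)}.
\]

Take $M=\lfloor1/\beta\rfloor\le2^{O(m)}$ independent inputs $x^1,\dots,x^M$, and set
\[
f=\bigvee_{b}g(x^b),\qquad H=\sum_bh(x^b)\prod_{b'\ne b}\one[x^{b'}\notin\cE].
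\]
Because $g$ and $h$ vanish outside $\cE$, at most one summand is nonzero, and $f=g(x^b)$ wherever the $b$th one is. Thus $|H|\le1$, $\E H=0$, and
\[
\E[fH]=M(1-\beta)^{M-1}\E[gh]=\Omega(1/\sqrt{\log m}),\qquad \disc(H)\le M\disc(h)\le2^{-\Omega(m\log m)}.
\]
Here we used $M\beta\ge1/2$ and $(1-\beta)^{M-1}\ge1/e$.

Choose $p$ so that $m=\Theta(\log s/\log\log\log s)$ and $f$ has size at most $s$. Then $1/p=\Theta(m\log m)\le\log^2s$. For small $c$ we have $\E[fH]\ge2\eps$ and $\disc(H)\le1/W$. If $\E|f-P|\le\eps$, then $|\E[HP]|\ge\eps$, and Fact~\ref{fact:disc} gives (i). For (ii), take $\mu'=(1+H)\mu_p$.
\end{proof}

\subsection{Mansour's theorem over product spaces}

We reduce to uniform bits by restricting each variable to two random values, a device used by Blais, O'Donnell, and Wimmer~\cite{BOW10}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Delete the terms of probability less than $\eps/(4s)$. The resulting DNF $f'$ has $\|f-f'\|_2^2\le\eps/4$. Each nontrivial condition fails with probability at least $p$, so every remaining term involves at most $W=\lceil\ln(4s/\eps)/p\rceil$ variables.

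For each variable, fix a real orthonormal basis of functions that contains the constant $1$. Expand $f'$ in products of these functions, and let $f_T$ be the part whose nonconstant factors are indexed exactly by $T$. For independent inputs $x,y$, define $F_{x,y}:\{-1,1\}^n\to\{0,1\}$ by evaluating $f'$ at the point whose $i$th coordinate is $x_i$ if $z_i=1$ and $y_i$ if $z_i=-1$. This is a DNF of size at most $s$ and width at most $W$.

Under this substitution a nonconstant basis function $\phi$ becomes
\[
\tfrac12\big(\phi(x_i)+\phi(y_i)\big)+z_i\cdot\tfrac12\big(\phi(x_i)-\phi(y_i)\big).
\]
Each of the two coefficients has mean zero, second moment $1/2$, and conditional expectation $\phi(x_i)/2$ given $x_i$. Coefficients arising from different $\phi$ are orthogonal. Multiplying over coordinates yields
\begin{equation}\label{eq:twopoint}
\E\big[\widehat{F_{x,y}}(S)^2\big]=\sum_{T\supseteq S}2^{-|T|}\|f_T\|_2^2,
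\qquad
\E\big[\widehat{F_{x,y}}(S)\mid x_S\big]=2^{-|S|}f_S(x_S).
\end{equation}

Take $d_0$ from Fact~\ref{fact:mansour}(i) with $\delta=\eps/8$, and let $P=\sum_{|T|<2d_0}f_T$. If $|T|\ge2d_0$, at least half of the subsets of $T$ have size at least $d_0$. So the first identity in~\eqref{eq:twopoint} gives
\[
\|f'-P\|_2^2\le2\,\E\sum_{|S|\ge d_0}\widehat{F_{x,y}}(S)^2\le\eps/4,
\]
and hence $\|f-P\|_2^2\le\eps$.

Writing $f_S=\sum_af_S(a)\one[x_S=a]$ shows that $\wt(f_S)\le p^{-|S|}\E|f_S|$. By the second identity in~\eqref{eq:twopoint} and Fact~\ref{fact:mansour}(ii),
\[
\wt(P)\le\sum_{d<2d_0}(2/p)^d\,\E\sum_{|S|=d}\big|\widehat{F_{x,y}}(S)\big|\le\sum_{d<2d_0}(8eW/p)^d,
\]
which is the stated bound.
\end{proof}

\section{Conclusion}

\subsection{Open problems}

For biased bits, can the factor $\log\log\log s$ be removed from Theorem~\ref{thm:bits}? We pay it to make rows with two elements rare enough to be listed explicitly. Does Theorem~\ref{thm:lone} hold with constant $\eps$? Can the same lower bounds be proved for the \emph{number} of product functions, with unrestricted coefficients? Finally, our lower bound stops improving at $q\approx\log s$, while our upper bound keeps growing with $q$. We do not know the right answer for unrestricted alphabets.

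\subsection{What does this mean for uniform bits?}

Writing each symbol of $[q]$ with $\log q$ bits turns our formulas into ordinary DNFs. The direct conversion multiplies $\log s$ by about $\log q$, which cancels the gain. There is a reason for this. Suppose that $\pi$ is a function of uniform bits, and that for every $I$ and every input, the set $\pi(I)$ can be certified by $w$ of those bits. A flip that changes $\pi$ changes $\pi(I)$ for at least half of all $I$, so $\pi$ has sensitivity at most $2w$. The edge-isoperimetric inequality then bounds the entropy of $\pi$ by $2w$. Our construction needs entropy $k\log k$ at cost about $k$.

So the original conjecture may well be true. But a proof of it must use a property of uniform bits that degrades as the alphabet grows or the bias shrinks, as isoperimetry and hypercontractivity do. An argument that relies only on independence and on the way terms intersect, and that works over every alphabet, cannot improve on $s^{O(\log\log s)}$.

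\end{document}
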